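\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\III}{III}
\DeclareMathOperator{\vN}{vN}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\GL}{GL}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\A{{\mathcal A}}

\title{The classification problem for noncommutative $L^p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1\le p<\infty$, $p\ne2$. We prove that the $L^p$-spaces of separable $\II_1$ factors fall into continuum many Banach space isomorphism classes, that their isomorphism relation is not smooth, and that no separable Banach space contains complemented copies of all of them. For von Neumann algebras of type $\II_1$, isomorphism of the $L^p$-spaces is not Borel reducible to any Polish group action. We also show that the Schatten class $S_p$ fails the uniform approximation property for all $1<p<\infty$, $p\ne 2$.
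\end{abstract}

\section{Introduction}

Sasyk and T\"ornquist \cite{ST} proved that factors cannot be classified by countable structures. Their method is to build a Borel family of factors in which a form of property (T) keeps the isomorphism classes small, and then to apply descriptive set theory. In this paper we carry that method over to the Banach spaces $L^p(M)$, where an isomorphism need not respect the product, the order or the matrix norms.

For equivalence relations $E$ and $F$ on standard Borel spaces, $E\le_BF$ means that some Borel map $f$ satisfies
$$
uEv\iff f(u)Ff(v).
$$
The relation $E$ is {\it smooth} if it reduces in this way to equality of reals. It is {\it below a group action} if it reduces to the orbit relation of a Borel action of a Polish group. Every relation that is classifiable by countable structures is below a group action. We write $=^+$ for the relation on $(2^\N)^\N$ of enumerating the same countable set. It is not smooth.

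All von Neumann algebras below have separable predual, and we regard them as points of the Effros Borel space $\vN(\mathcal H)$ of \cite{Effros}. If $M$ has a faithful normal tracial state $\tau$, then $L^p(M)$ is the completion of $M$ in the norm $\tau(|\xi|^p)^{1/p}$. Up to isometry it does not depend on $\tau$; see \cite{PX} for background. Write $M\simeq_pN$ if $L^p(M)$ and $L^p(N)$ are isomorphic Banach spaces.

For $p\ne2$ there are just two separable infinite-dimensional commutative $L^p$-spaces, $\ell^p$ and $L^p[0,1]$. How many noncommutative ones are there, and can they be classified? Our first result determines the number. In Theorems 1--4 we fix $1\le p<\infty$ with $p\neq 2$.

\begin{thm}\label{main}
There are continuum many $\II_1$ factors whose $L^p$-spaces are pairwise non-isomorphic. More precisely, there are a Cantor set $P$ and ICC groups $G_C$, indexed by the nonempty countable sets $C\subseteq P$, such that $L^p(L(G_C))$ is isomorphic to a complemented subspace of $L^p(L(G_D))$ if and only if $C\subseteq D$. Moreover, $=^+$ is Borel reducible to $\simeq_p$ on $\II_1$ factors, so the latter relation is not smooth.
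\end{thm}

Ozawa \cite{Ozawa} showed that no separable $\II_1$ factor contains all the others. In \S3 we obtain a Banach space counterpart:

\begin{thm}\label{univ}
No separable Banach space contains a complemented isomorphic copy of $L^p(M)$ for every $\II_1$ factor $M$.
\end{thm}

The closest earlier work is that of Haagerup, Rosenthal and Sukochev \cite{HRS}. They showed that the infinite-dimensional hyperfinite semifinite algebras give exactly thirteen $L^p$-spaces. They also showed that the free group factors give only one, as do the injective factors of types $\III_\lambda$, $0<\lambda\le1$. Haagerup and Musat \cite{HM} found continuum many injective $\III_0$ factors whose preduals are pairwise not {\it completely} isomorphic. That result concerns $p=1$ and a finer equivalence relation than ours. We know of no earlier construction of infinitely many Banach isomorphism types of separable infinite-dimensional noncommutative $L^p$-spaces.

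When the algebras are allowed a center, we prove in \S4 a stronger obstruction to classification.

\begin{thm}\label{ksigma}
Every $K_\sigma$ equivalence relation is Borel reducible to $\simeq_p$ on countable direct sums of $\II_1$ factors. Hence $\simeq_p$ on algebras of type $\II_1$ is not below a group action, and in particular it is not classifiable by countable structures.
\end{thm}

By contrast, $*$-isomorphism of factors is below a group action \cite{ST}. The proofs of Theorems 1--3 also work for $p=\infty$, with reduced group $C^*$-algebras and their $c_0$-sums in place of the $L^p$-spaces. Thus there are continuum many reduced group $C^*$-algebras up to Banach space isomorphism.

The estimate behind these theorems has one more consequence, proved in \S5.

\begin{thm}\label{ap}
The spaces $L^p(L(G_C))$ fail Grothendieck's approximation property. If $p>1$, then $S_p$ fails the uniform approximation property.
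\end{thm}

Szankowski \cite{Sz} proved the second statement for $p>80$. Lafforgue and de la Salle \cite{LdlS} found, for each $1<p<\infty$ with $p\ne2$, groups whose $L^p$-space fails the {\it operator space} approximation property.

\medskip

The proof combines several known ideas. We construct a limit of averaged traces, as Enflo did \cite{Enflo}. We then run a separability argument, which goes back to Connes \cite{Connes} for property (T) factors and to Johnson and Szankowski \cite{JS} for Banach spaces. The Schatten norm estimate in a finite Heisenberg group, and the use of a large Heisenberg group when $p$ is near $2$, come from \cite{Laf,LdlS}. The way we enlarge a product of six averages over root subgroups comes from Oppenheim \cite{Opp} and de Laat and de la Salle \cite{dLdlS}.

The estimates of \cite{LdlS} require completely bounded maps. Our new observation is that the measures we use already contain an average over a large finite group commuting with the Heisenberg group. This average supplies the missing matrix norms.

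\section{The rigidity estimate}

From now on $1\le p\le\infty$ and $p\ne2$. Let $p'$ be the conjugate exponent and put $q=\max(p,p')>2$. Fix an integer $n\geq 3$ with
\begin{equation}\label{n}
\frac{n-1}{2}-\frac nq\ge1.
\end{equation}

\paragraph{The spaces $X_p(G)$.} Let $G$ be a countable group. We view $\C G$ inside $L(G)$, whose trace is $\tau$. Let $X_p(G)$ be the completion of $\C G$ in $\|\cdot\|_p$. This is $L^p(L(G))$ for $p<\infty$, and $C^*_r(G)$ for $p=\infty$.

If $G_0\le G$, then $X_p(G_0)\subseteq X_p(G)$ isometrically, and the conditional expectation is a contractive projection onto $X_p(G_0)$. Along an increasing sequence of subgroups with union $G$, these projections tend pointwise to the identity. For a finite subgroup $K$ we put $m_K=|K|^{-1}\sum_{g\in K}g$.

\paragraph{The groups $\Gamma_\alpha$.} Let $\F_2$ be the field with two elements. A {\it monomial} is a word in the letters $x,y$, possibly empty, in which $y$ occurs at most twice. Let $\A$ be the $\F_2$-algebra with the monomials as a basis. The product of two monomials is their concatenation if that is a monomial, and is $0$ otherwise. For $\alpha\in2^\N$ put
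$$
I_\alpha=\spn\{x^iyx^{2j+\alpha(j)}yx^l:i,j,l\ge0\},\qquad \A_\alpha=\A/I_\alpha .
$$
Note that $I_\alpha$ is a two-sided ideal and that $\F_2[x]$ embeds in $\A_\alpha$.

Let $B=M_n(\A)$. Let $\Gamma\le\GL_3(B)$ be generated by the elementary matrices $e_{ij}(b)$, where $i\ne j$ and $b\in B$. Let $\Gamma_\alpha$ be the image of $\Gamma$ in $\GL_3(M_n(\A_\alpha))$, and let $\pi_\alpha:\C\Gamma\to\C\Gamma_\alpha$ be the quotient map. If $\{i,j,l\}=\{1,2,3\}$, then
$$
[e_{ij}(b),e_{jl}(b')]=e_{il}(bb'),
$$
and $e_{il}(B)$ commutes with both $e_{ij}(B)$ and $e_{jl}(B)$.

The elements $E_{rr'}w$, with $E_{rr'}$ a matrix unit and $w$ a monomial, form a basis of $B$. Let $B_a$ be the span of those for which the length $|w|$ is at most $a$. Then $B_aB_b\subseteq B_{a+b}$ and $\dim B_a=O(a^3)$. For a finite subspace $V\subseteq B$ we write $m_{ij}(V)=m_{e_{ij}(V)}$, and we abbreviate $m_{ij}(B_a)$ to $m_{ij}(a)$.

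\paragraph{A seminorm on $\C\Gamma$.} For $\mu\in\C\Gamma$ define
$$
\|\mu\|_*=\sup\Big|\sum_{g\in\Gamma}\mu(g)\,\Omega(\pi_\alpha g,\pi_\beta g)\Big|.
$$
The supremum is over all $\alpha,\beta\in2^\N$ and all sesquilinear forms $\Omega$ on $\C\Gamma_\alpha\times\C\Gamma_\beta$ such that
\begin{equation}\label{form}
|\Omega(\xi,\eta)|\le\|\xi\|_p\|\eta\|_{p'}.
\end{equation}
The norms in \eqref{form} are invariant under left and right translations, so $\|\cdot\|_*$ is too. Therefore
\begin{equation}\label{conv}
\|\mu_1\,\mu\,\mu_2\|_*\le\|\mu\|_*\quad\text{for all probability measures }\mu_1,\mu_2\in\C\Gamma.
\end{equation}

Below, $\lambda_H$ is the left regular representation of $H$, and Schatten norms are not normalized.

\begin{lem}\label{schur}
Let $H,K\le\Gamma$ be finite $2$-groups that commute with each other, and suppose that every $\pi_\alpha$ is injective on $K$. Let $\kappa$ be the probability that two independent uniform elements of $K$ commute. Then every real-valued $\nu\in\C H$ satisfies
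$$
\|m_K\nu\|_*\le\|\lambda_H(\nu)\|_{S_q}+\kappa|H|^2\|\nu\|_{\ell^1}.
$$
\end{lem}

\begin{proof}
Put $d=|H|$. Let $z\in\C K$ be the central projection onto the matrix blocks of size at least $d$. The number of blocks is the number of conjugacy classes of $K$, which is $\kappa|K|$. Hence $\tau(1-z)\le\kappa d^2$. The block sizes and $d$ are powers of $2$, so there are matrix units $(f_{ab})_{a,b\in H}$ in $\C K$ with $\sum_af_{aa}=z$. (They are all zero if $z=0$.)

Fix $\alpha,\beta$ and a form $\Omega$ satisfying \eqref{form}. For $h,h'\in H$ define a form on $\C K$ by
$$
\Psi_{h,h'}(\xi,\eta)=\frac1{|K|^2}\sum_{g,g'\in K}
\Omega\big(\pi_\alpha(g\xi g'h),\pi_\beta(g\eta g'h')\big).
$$
This form is $K\times K$-invariant, and the blocks of $\C K$ are pairwise inequivalent irreducible $K\times K$-modules. By Schur's lemma, $\Psi_{h,h'}(\xi,\eta)=\tau(c_{h,h'}\xi\eta^*)$ for some central $c_{h,h'}\in\C K$. It follows that
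\begin{align}
\Psi_{h,h'}(f_{ab},f_{a'b'})&=\delta_{aa'}\delta_{bb'}\,d^{-1}\Psi_{h,h'}(z,z),\label{orth}\\
\Psi_{h,h}(1,1)&=\Psi_{h,h}(z,z)+\Psi_{h,h}(1-z,1-z).\notag
\end{align}
The quantity to be estimated is $\sum_h\nu(h)\Psi_{h,h}(1,1)$. Since $\pi_\alpha$ and $\pi_\beta$ preserve the trace on $\C K$,
$$
|\Psi_{h,h}(1-z,1-z)|\le\|\pi_\alpha(1-z)\|_p\,\|\pi_\beta(1-z)\|_{p'}\le\tau(1-z)\le\kappa d^2.
$$
Put $\psi(h)=\Psi_{h,h}(z,z)$. It remains to show that $|\sum_h\nu(h)\psi(h)|\le\|\lambda_H(\nu)\|_{S_q}$.

For a real matrix $A=(A_{ab})_{a,b\in H}$ put
$$
\xi_A=\sum_{a,b}A_{ab}f_{ab}\,ab^{-1}=U\Big(\sum_{a,b}A_{ab}f_{ab}\Big)U^*,
\qquad\text{where } U=\sum_af_{aa}\,a.
$$
Here $U$ is a partial isometry, and each $f_{aa}$ has trace at most $1/d$. So for real matrices $A,A'$,
$$
\|\pi_\alpha\xi_A\|_p\le d^{-1/p}\|A\|_{S_p},\qquad
\|\pi_\beta\xi_{A'}\|_{p'}\le d^{-1/p'}\|A'\|_{S_{p'}}.
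$$
Average $\Omega(\pi_\alpha(g\xi_Ag'),\pi_\beta(g\xi_{A'}g'))$ over $g,g'\in K$. By \eqref{orth} the average equals $d^{-1}\sum_{a,b}A_{ab}A'_{ab}\psi(ab^{-1})$. Thus \eqref{form} gives
$$
\Big|\sum_{a,b}A_{ab}A'_{ab}\,\psi(ab^{-1})\Big|\le\|A\|_{S_p}\|A'\|_{S_{p'}}.
$$
Take whichever of $A,A'$ is measured in $S_q$ to be $(\nu(ab^{-1}))_{a,b}=\lambda_H(\nu)$. Take the other to be the rank one projection with all entries $1/d$. This gives the required inequality.
\end{proof}

\begin{lem}\label{move}
There is a summable sequence $(\delta_k)_{k\ge9}$ with the following property. Let $\{i,j,l\}=\{1,2,3\}$, let $a,b\ge k$, and let $c,c'\in[2k,5k]$ satisfy $c,c'\le a+b-k$. Then
$$
\big\|m_{ij}(a)\big(m_{il}(c)-m_{il}(c')\big)m_{jl}(b)\big\|_*\le\delta_k.
$$
The same holds with the two outer factors interchanged.
\end{lem}

\begin{proof}
Put $s=\lfloor\sqrt k\rfloor$. We may assume $c<c'$. Pass from $B_c$ to $B_{c'}$ by adding basis elements one at a time, in order of length. A single step replaces a space $V$ by $V^+=V\oplus\F_2E_{rr'}w$, where $2k<|w|\le a+b-k$ and $V\supseteq B_{|w|-1}$. We will show that
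\begin{equation}\label{step}
\big\|m_{ij}(a)\big(m_{il}(V)-m_{il}(V^+)\big)m_{jl}(b)\big\|_*\le2^{-s}+2^{4ns+2-k}.
\end{equation}
Then $\delta_k=(2^{-s}+2^{4ns+2-k})\dim B_{5k}$ works, and it is summable because $\dim B_{5k}=O(k^3)$.

\medskip
\noindent{\it The group $H$.} Let $t_0=\max(0,|w|-b)$. Our hypotheses give $t_0+k\le\min(a,|w|)$. At most two of the letters of $w$ in positions $t_0+1,\dots,t_0+k$ are equal to $y$, and $(k-2)/3\ge s-1$. So these positions contain $s-1$ consecutive letters $x$, and we can write
$$
w=w_1x^{s-1}w_2,\qquad |w_1x^{s-1}|\le a,\qquad |x^{s-1}w_2|\le b.
$$
For $0\le t<s$ and $|d|<s$ put
$$
u_t=w_1x^t,\qquad v_t=x^{s-1-t}w_2,\qquad w^{(d)}=w_1x^{s-1+d}w_2.
$$
The $w^{(d)}$ are distinct monomials, $w^{(0)}=w$, and $u_tv_{t'}=w^{(t-t')}$. Define
\begin{align*}
H_1&=e_{ij}\big(\spn\{E_{rf}u_t:1\le f<n,\ 0\le t<s\}\big)\subseteq e_{ij}(B_a),\\
H_2&=e_{jl}\big(\spn\{E_{fr'}v_t:1\le f<n,\ 0\le t<s\}\big)\subseteq e_{jl}(B_b),\\
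Z&=e_{il}\big(\spn\{E_{rr'}w^{(d)}:|d|<s\}\big).
\end{align*}
Then $H=H_1H_2Z$ is a $2$-group in which $Z$ is central. Both $H_1$ and $H_2$ have order $N=2^{(n-1)s}$, and $|H|=N^2|Z|\le2^{2ns}$.

Let $Z^-$ and $Z^0$ be the subgroups of $Z$ obtained by using only $d<0$, respectively $d\le0$. Note that $Z^-\subseteq e_{il}(V)$. Put
$$
\nu=m_{H_1}(m_{Z^-}-m_{Z^0})m_{H_2}.
$$

\noindent{\bf Claim.} $\|\lambda_H(\nu)\|_{S_q}\le2^{-s}$.

\medskip
\noindent{\it Proof of Claim.} Decompose $\ell^2(H)$ according to the characters $\chi$ of $Z$. The middle factor of $\nu$ projects onto the components for which $\chi$ is trivial on $Z^-$ but not on $Z^0$. There are $2^{s-1}$ such $\chi$.

Fix one of them. In the bases above, the pairing $(h_1,h_2)\mapsto\chi([h_1,h_2])$ on $H_1\times H_2$ is given by a matrix over $\F_2$ that is block diagonal in $f$. Each block is triangular with ones on the diagonal, so the pairing is nondegenerate.

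Let $P_1,P_2$ be the projections by which $m_{H_1},m_{H_2}$ act on the $\chi$-component. For $h_2\in H_2\setminus\{1\}$ we have
$$
P_1\lambda_H(h_2)P_1=\frac1N\sum_{h_1\in H_1}\chi([h_1,h_2])\,\lambda_H(h_2)P_1=0.
$$
Hence $P_1P_2P_1=N^{-1}P_1$. The rank of $P_1$ is $|H|/(|H_1||Z|)=N$. So $P_1P_2$ has exactly $N$ nonzero singular values, all equal to $N^{-1/2}$. By \eqref{n},
$$
\|\lambda_H(\nu)\|_{S_q}=(2^{s-1}N)^{1/q}N^{-1/2}\le2^{ns/q-(n-1)s/2}\le2^{-s}.
$$
This proves the Claim.

\medskip
\noindent{\it The group $K$.} We now use the index $f=n$, which was left out of $H$. Let $W_k$ be the space of polynomials in $x$ of degree less than $k$, and put
$$
K_1=e_{ij}(E_{rn}W_k),\qquad K_2=e_{jl}(E_{nr'}W_k),\qquad K_3=e_{il}(E_{rr'}W_{2k}).
$$
These groups lie in $e_{ij}(B_a)$, $e_{jl}(B_b)$ and $e_{il}(V)$, respectively. Their product $K$ is a $2$-group on which every $\pi_\alpha$ is injective. It commutes with $H$, because $E_{rn}E_{fr'}=E_{rf}E_{nr'}=0$ for $f<n$.

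Two elements of $K$ whose $K_1$- and $K_2$-coordinates are the polynomials $(b_1,b_2)$ and $(b_1',b_2')$ commute exactly when $b_1b_2'=b_1'b_2$. If $b_1\ne0$, at most one $b_2'$ solves this equation. Therefore $\kappa\le2^{1-k}$. Since $\|\nu\|_{\ell^1}\le2$, Lemma \ref{schur} gives
$$
\|m_K\nu\|_*\le2^{-s}+2^{4ns+2-k}.
$$

Finally, $m_K\nu=m_{K_1}\,\nu\,m_{K_3}m_{K_2}$. The average over a group absorbs the average over any subgroup, so
$$
m_{ij}(a)\,(m_K\nu)\,m_{il}(V)\,m_{jl}(b)
=m_{ij}(a)\big(m_{il}(V)-m_{il}(V^+)\big)m_{jl}(b).
$$
Now \eqref{step} follows from \eqref{conv}. For the other order of the outer factors, use $\nu^*$ in place of $\nu$, together with $m_K\nu^*=m_{K_2}\,\nu^*m_{K_3}m_{K_1}$.
\end{proof}

Define probability measures on $\Gamma$ by
$$
\mu_k=m_{12}(2k)\,m_{13}(4k)\,m_{23}(2k)\,m_{21}(2k)\,m_{31}(4k)\,m_{32}(2k).
$$

\begin{lem}\label{cauchy}
For $k\ge9$ we have $\|\mu_k-\mu_{k+1}\|_*\le8\delta_k$.
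\end{lem}

\begin{proof}
Any three consecutive terms of the cyclic sequence $12,13,23,21,31,32$ have the form $ij,il,jl$ or $jl,il,ij$. Consider a product of averages whose indices follow this sequence, in either direction, and whose parameters lie in $[2k,5k]$. Suppose that the parameters of the two neighbours of some factor add up to at least $6k$. By Lemma \ref{move} and \eqref{conv}, we may change the parameter of that factor within $[2k,5k]$ at a cost of at most $\delta_k$.

Put $a=2k$ and $b=2k+2$, and note that $2b\le5k$. Starting from $\mu_k$, we make six such changes:
\begin{align*}
(a,2a,a,a,2a,a)&\to(a,2a,2a,a,2a,a)\to(a,2b,2a,a,2a,a)\\
&\to(a,2b,b,a,2a,a)\to(a,2b,b,2a,2a,a)\\
&\to(a,2b,b,2a,2b,a)\to(a,2b,b,b,2b,a).
\end{align*}
If $c\ge a_1+a_2$, then $m_{ij}(a_1)m_{il}(c)m_{jl}(a_2)$ is the average over a finite subgroup, so it equals the same product in reverse order. Reversing the first three and the last three factors, we see that the measure we have reached is
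$$
m_{23}(b)\,m_{13}(2b)\,m_{12}(a)\,m_{32}(a)\,m_{31}(2b)\,m_{21}(b).
$$
Two more changes replace each $a$ by $b$. Reversing both triples again gives $\mu_{k+1}$.
\end{proof}

For a bounded operator $T:X_p(\Gamma_\alpha)\to X_p(\Gamma_\beta)$ put
$$
\tr_k(T)=\sum_{g\in\Gamma}\mu_k(g)\,\tau\big(T(\pi_\alpha g)(\pi_\beta g)^*\big).
$$
The next theorem is our substitute for property (T).

\begin{thm}\label{rigid}
The limit $\tr(T)=\lim_k\tr_k(T)$ exists, is linear in $T$, and has the following properties.
\begin{enumerate}
\item[\rm(i)] There are $\varepsilon_k\to0$, independent of $\alpha$, $\beta$ and $T$, such that $|\tr(T)-\tr_k(T)|\le\varepsilon_k\|T\|$.
\item[\rm(ii)] If a bounded sequence $T_i$ tends pointwise to $T$, then $\tr(T_i)\to\tr(T)$.
\item[\rm(iii)] If $\alpha=\beta$, then $\tr(\mathrm{id})=1$ and $|\tr(T)|\le\sup_{g\in\Gamma_\alpha}|\tau(T(g)g^*)|$.
\item[\rm(iv)] If $\alpha\ne\beta$, then $\tr(T)=0$.
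\end{enumerate}
\end{thm}

\begin{proof}
If $\|T\|\le1$, the form $\tau(T(\xi)\eta^*)$ satisfies \eqref{form} by H\"older's inequality. So Lemma \ref{cauchy} gives the existence of the limit, and (i) with $\varepsilon_k=8\sum_{j\ge k}\delta_j$. Each $\tr_k$ involves only finitely many values of $T$, so (ii) follows from (i). Part (iii) holds because $\mu_k$ is a probability measure.

For (iv), choose $j$ with $\alpha(j)\ne\beta(j)$. Suppose first that $p>2$, and let
$$
D_k=e_{13}\big(\spn\{E_{11}\,yx^{2j+\alpha(j)}yx^t:0\le t<k\}\big).
$$
This group has order $2^k$. It is killed by $\pi_\alpha$, and $\pi_\beta$ is injective on it. For large $k$ we have $\mu_k=m_{D_k}\mu_k$, and so
$$
|\tr_k(T)|=\Big|\sum_g\mu_k(g)\,\tau\big(T(\pi_\alpha g)\,\pi_\beta(m_{D_k}g)^*\big)\Big|
\le\|T\|\,\|\pi_\beta(m_{D_k})\|_{p'}\le2^{-k/2}\|T\|.
$$
If $p<2$, define $D_k$ using $\beta(j)$ instead. The same computation then gives $|\tr_k(T)|\le\|T\|\,\|\pi_\alpha(m_{D_k})\|_p\le2^{-k/2}\|T\|$.
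\end{proof}

\section{The factor case}

\paragraph{An isomorphism invariant.} For a Banach space $X$, let $\Sigma(X)$ be the set of those $\alpha\in2^\N$ for which there are bounded operators
$$
T:X_p(\Gamma_\alpha)\to X,\qquad S:X\to X_p(\Gamma_\alpha)\qquad\text{with }\tr(ST)\ne0.
$$
Clearly $\alpha\in\Sigma(X_p(\Gamma_\alpha))$. If $X$ is isomorphic to a complemented subspace of $Y$, then $\Sigma(X)\subseteq\Sigma(Y)$.

\begin{lem}\label{ctble}
If $X$ is separable, then $\Sigma(X)$ is countable.
\end{lem}

\begin{proof}
Suppose not. Then there is a constant $L$ such that, for uncountably many $\alpha$, we can choose $T_\alpha$ and $S_\alpha$ of norm at most $L$ with $\tr(S_\alpha T_\alpha)=1$. Fix $k$ with $\varepsilon_kL^2\le1/4$. Since $X$ is separable and $\mu_k$ has finite support, two distinct such parameters $\alpha,\beta$ satisfy
$$
\|T_\alpha(\pi_\alpha g)-T_\beta(\pi_\beta g)\|\le\frac1{4L}\qquad\text{whenever }\mu_k(g)>0.
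$$
Then $|\tr_k(S_\beta T_\alpha)-\tr_k(S_\beta T_\beta)|\le1/4$. By Theorem \ref{rigid}(i), $|\tr(S_\beta T_\alpha)-1|\le3/4$. This contradicts Theorem \ref{rigid}(iv).
\end{proof}

\paragraph{The groups $G_C$.} For a nonempty countable set $C\subseteq2^\N$, let $G_C$ be the free product of countably infinitely many copies of each $\Gamma_\alpha$, $\alpha\in C$. This group is ICC, so $L(G_C)$ is a $\II_1$ factor. If $C\subseteq D$, then $G_C\le G_D$. In addition, $C\subseteq\Sigma(X_p(G_C))$.

\begin{proof}[Proof of Theorem \ref{univ}]
If $X$ contains a complemented copy of $X_p(G_{\{\alpha\}})$ for every $\alpha$, then $\Sigma(X)=2^\N$. By Lemma \ref{ctble}, $X$ is not separable.
\end{proof}

For $\vec\alpha=(\alpha_i)\in(2^\N)^\N$, let $G(\vec\alpha)$ be the free product of the groups $\Gamma_{\alpha_i}$, taken over all $(i,j)\in\N^2$. It is isomorphic to $G_C$ for $C=\{\alpha_i:i\in\N\}$.

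\begin{lem}\label{borel}
The factors $L(G(\vec\alpha))$ can be represented on $\ell^2(\N)$ so that they depend on $\vec\alpha$ in a Borel way. Moreover, the set $\{(\alpha,\vec\alpha):\alpha\in\Sigma(X_p(G(\vec\alpha)))\}$ is analytic.
\end{lem}

\begin{proof}
Every $G(\vec\alpha)$ is a quotient of the fixed group $F$, the free product of copies of $\Gamma$ indexed by $\N^2$. Whether a given element of $F$ is trivial in $G(\vec\alpha)$ depends on finitely many bits of $\vec\alpha$. Fix an enumeration of $F$, and list the elements of $G(\vec\alpha)$ in the order of their first representatives. This identifies $\ell^2(G(\vec\alpha))$ with $\ell^2(\N)$, and the unitary of each $g\in F$ becomes a Borel function of $\vec\alpha$. By \cite{Effros}, the von Neumann algebra generated by countably many Borel functions is a Borel function.

For $\xi$ in the countable ring $\Q(i)F$, the moments of $\xi^*\xi$ in $L(G(\vec\alpha))$ are locally constant in $\vec\alpha$. They determine $\|\xi\|_p$, which is therefore a Borel function of $\vec\alpha$. The same holds for $\Q(i)\Gamma$ and the parameter $\alpha$.

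Code an operator $T:X_p(\Gamma_\alpha)\to X_p(G(\vec\alpha))$ by a map $c_T:\Q(i)\Gamma\times\N\to\Q(i)F$ with $\|T\xi-c_T(\xi,m)\|_p\le2^{-m}$. Code an operator $S$ in the opposite direction in the same way. The codes range over Polish spaces. Being the code of a bounded linear operator is a Borel condition, since it is expressed by countable quantification over inequalities between the norms above. The function
$$
\tr(ST)=\lim_k\lim_m\lim_{m'}\sum_g\mu_k(g)\,
\tau\big(\pi_\alpha(c_S(c_T(g,m),m')\,g^{-1})\big)
$$
is Borel as well. So the set in the statement is the projection of a Borel set.
\end{proof}

\begin{lem}\label{cantor}
There is a Cantor set $P\subseteq2^\N$ such that $\Sigma(X_p(G_C))\cap P=C$ for every nonempty countable $C\subseteq P$.
\end{lem}

\begin{proof}
For $r\ge1$ let
$$
R_r=\{(\alpha,\alpha_1,\dots,\alpha_r):\alpha\in\Sigma(X_p(G_{\{\alpha_1,\dots,\alpha_r\}}))\}.
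$$
By Lemma \ref{borel} this set is analytic, so it has the Baire property. By Lemma \ref{ctble} its section over each $(\alpha_1,\dots,\alpha_r)$ is countable. Hence $R_r$ is meagre, by the Kuratowski--Ulam theorem. Mycielski's theorem \cite[19.1]{Kechris} now gives a Cantor set $P$ such that no tuple of distinct elements of $P$ lies in any $R_r$.

Let $C\subseteq P$, and suppose that $S,T$ witness $\alpha\in\Sigma(X_p(G_C))\cap P$. Write $C$ as an increasing union of nonempty finite sets $C_i$, and let $\mathcal E_i$ be the conditional expectation onto $X_p(G_{C_i})$. By Theorem \ref{rigid}(ii), $\tr(S\mathcal E_iT)\ne0$ for some $i$. Thus $\alpha\in\Sigma(X_p(G_{C_i}))$, and the choice of $P$ forces $\alpha\in C_i$. The opposite inclusion was noted above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C,D\subseteq P$. If $C\subseteq D$, then $X_p(G_C)$ is complemented in $X_p(G_D)$. Conversely, a complemented embedding gives $\Sigma(X_p(G_C))\subseteq\Sigma(X_p(G_D))$, and hence $C\subseteq D$ by Lemma \ref{cantor}.

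In particular, for $\vec\alpha,\vec\beta\in P^\N$ we have $L(G(\vec\alpha))\simeq_pL(G(\vec\beta))$ exactly when $\vec\alpha$ and $\vec\beta$ enumerate the same set. After identifying $P$ with $2^\N$, this is a reduction of $=^+$. It is Borel by Lemma \ref{borel}.
\end{proof}

\section{Isomorphism is not below a group action}

The spaces in this section will not be distinguished by $\Sigma(X)\cap P$. We distinguish them by asking which subsets of that set can be witnessed inside a single group algebra. The tool is a standard gliding hump argument.

\begin{lem}\label{hump}
Let $1\le r<2$, let $Y$ be the $\ell^r$-sum of Banach spaces $Y_0,Y_1,\dots$, and let $Q_I$ be the projection onto the summands with index $i\ge I$. For every bounded operator $U:\ell^2(G)\to Y$,
$$
\lim_{I\to\infty}\ \sup_{g\in G}\|Q_IU\delta_g\|=0.
$$
\end{lem}

\begin{proof}
The supremum decreases with $I$. Suppose that its limit exceeds some $\varepsilon>0$. For each fixed $g$ we have $\|Q_IU\delta_g\|\to0$. So we can choose distinct $g_1,g_2,\ldots\in G$, and projections $P_1,P_2,\dots$ onto disjoint finite sets of summands, with $\|P_tU\delta_{g_t}\|\ge\varepsilon$. Let $\epsilon_1,\epsilon_2,\dots$ be independent random signs. By convexity,
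$$
N\varepsilon^r\le\sum_{t\le N}\mathbb E\,\Big\|P_tU\sum_{t'\le N}\epsilon_{t'}\delta_{g_{t'}}\Big\|^r
\le\mathbb E\,\Big\|U\sum_{t'\le N}\epsilon_{t'}\delta_{g_{t'}}\Big\|^r\le\|U\|^rN^{r/2}.
$$
This is false for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ksigma}]
For $\sigma,\rho\in\N^\N$ write $\sigma\sim\rho$ if $\sup_m|\sigma(m)-\rho(m)|<\infty$. Rosendal \cite{Ros} proved that every $K_\sigma$ equivalence relation is Borel reducible to $\sim$. So it suffices to reduce $\sim$ to $\simeq_p$.

Choose distinct points $\alpha_{m,j}\in P$ for $m,j\in\N$, and put
$$
C_i(\sigma)=\{\alpha_{m,j}:j\le\sigma(m)+i\},\qquad
M_\sigma=\bigoplus_{(i,l)\in\N^2}L(G_{C_i(\sigma)}).
$$
As in Lemma \ref{borel}, the map $\sigma\mapsto M_\sigma$ is Borel. The space $Y_\sigma=L^p(M_\sigma)$ is isometric to the $\ell^p$-sum of the spaces $X_p(G_{C_i(\sigma)})$ over $(i,l)\in\N^2$. For $p=\infty$ we take $Y_\sigma$ to be the $c_0$-sum. Every summand is repeated infinitely often, so $Y_\sigma$ is isomorphic to its square.

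Suppose that $|\sigma(m)-\rho(m)|\le d$ for all $m$. Then $C_i(\sigma)\subseteq C_{i+d}(\rho)$ and $C_i(\rho)\subseteq C_{i+d}(\sigma)$. So each of $Y_\sigma,Y_\rho$ is isomorphic to a complemented subspace of the other. Pe\l czy\'nski's decomposition method gives $Y_\sigma\cong Y_\sigma\oplus Y_\rho\cong Y_\rho$.

Suppose conversely that $Y_\sigma\cong Y_\rho$, and let $G=G_{C_0(\sigma)}$. There are bounded operators $T:X_p(G)\to Y_\rho$ and $S:Y_\rho\to X_p(G)$ with $ST=\mathrm{id}$. Let $Q_I$ be the projection of $Y_\rho$ onto the summands $(i,l)$ with $i\ge I$.

\medskip
\noindent{\bf Claim.} There is $I$ such that $|\tau(SQ_IT(g)\,g^*)|\le1/2$ for all $g\in G$.

\medskip
\noindent{\it Proof of Claim.} If $p<2$, then $\delta_g\mapsto g$ extends to a contraction $\ell^2(G)\to X_p(G)$. Apply Lemma \ref{hump} to its composition with $T$. If $p>2$, then $\delta_g\mapsto\tau(\,\cdot\,g^*)$ extends to a contraction $\ell^2(G)\to X_p(G)^*$. Apply Lemma \ref{hump} to its composition with $S^*$, which takes values in an $\ell^{p'}$-sum. This proves the Claim.

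\medskip
Let $\alpha\in C_0(\sigma)$. Let $\iota:X_p(\Gamma_\alpha)\to X_p(G)$ be the inclusion given by one copy of $\Gamma_\alpha$ in $G$, and let $\mathcal E$ be the corresponding conditional expectation. By the Claim and Theorem \ref{rigid}(iii),
$$
|\tr(\mathcal ES(1-Q_I)T\iota)|\ge1/2.
$$
The operator $1-Q_I$ is a pointwise limit of contractions, each a finite sum of coordinate projections with $i<I$. By Theorem \ref{rigid}(ii) and linearity, one of these coordinate projections contributes a nonzero trace. Hence $\alpha\in\Sigma(X_p(G_{C_i(\rho)}))$ for some $i<I$, and Lemma \ref{cantor} gives $\alpha\in C_I(\rho)$.

We have shown that $C_0(\sigma)\subseteq C_I(\rho)$, that is, $\sigma(m)\le\rho(m)+I$ for all $m$. By symmetry, $\sigma\sim\rho$. So $\sigma\mapsto M_\sigma$ is a Borel reduction.

The relation $E_1$ of eventual equality on $(2^\N)^\N$ is $K_\sigma$, and by \cite[Theorem 4.2]{KL} it is not below a group action. This gives the last assertion of the theorem.
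\end{proof}

\noindent{\it Remark.} This proof uses the center of $M_\sigma$. For factors, our lower bound is $=^+$, and we do not decide whether $\simeq_p$ on factors is classifiable by countable structures. We also do not decide whether $\simeq_p$ is a universal analytic equivalence relation, as isomorphism of arbitrary separable Banach spaces is \cite{FLR}.

\section{The approximation property}

We use two classical facts. First, if a Banach space $X$ has the approximation property, then every element of the projective tensor product $X\widehat\otimes X^*$ that annihilates the finite rank operators also annihilates the identity \cite[Theorem 1.e.4]{LT}. Second, if $X$ has the uniform approximation property, then every ultrapower of $X$ has the bounded approximation property \cite[\S9]{Heinrich}.

\begin{proof}[Proof of Theorem \ref{ap}]
Fix $\alpha\in C$ and put $X=X_p(\Gamma_\alpha)$. Consider the tensors
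$$
\theta_k=\sum_g\mu_k(g)\ \pi_\alpha g\otimes\tau(\,\cdot\,(\pi_\alpha g)^*)\in X\otimes X^*.
$$
Every bilinear form of norm one on $X\times X^*$ induces a form satisfying \eqref{form}. So the projective norm of $\theta_k-\theta_{k+1}$ is at most $\|\mu_k-\mu_{k+1}\|_*$. By Lemma \ref{cauchy}, $\theta_k$ converges to some $\theta\in X\widehat\otimes X^*$. The pairing of $\theta$ with an operator $T$ is $\tr(T)$, and this equals $1$ for the identity.

Now let $T=f(\cdot)h$, where $f\in X^*$ and $h\in\Gamma_\alpha$. Then $|\tr_k(T)|$ is at most $\|f\|$ times the mass of $h$ for the measure $\pi_\alpha(\mu_k)$. This mass tends to $0$, because the measure is left invariant under the group $\pi_\alpha(e_{12}(B_{2k}))$, whose order tends to infinity. By linearity and density, $\tr$ vanishes on all finite rank operators. Thus $X$ fails the approximation property. So does $X_p(G_C)$, in which $X$ is complemented.

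Assume now that $1<p<\infty$. Killing all monomials of length greater than $k$ gives finite quotients $F_k$ of $\Gamma_\alpha$, and each nontrivial element of $\Gamma_\alpha$ survives in all but finitely many of them. For $\xi\in\C\Gamma_\alpha$, the moments of $\xi^*\xi$ in $L(F_k)$ therefore converge to its moments in $L(\Gamma_\alpha)$, while the operator norms stay bounded. So the quotient maps define isometries
$$
J_r:X_r(\Gamma_\alpha)\to\prod_{\mathcal U}X_r(F_k),\qquad r=p,p',
$$
into the Banach space ultraproducts along a free ultrafilter $\mathcal U$. These isometries preserve the trace pairing. Since $X$ is the dual of $X_{p'}(\Gamma_\alpha)$, pairing against the range of $J_{p'}$ gives a contractive left inverse of $J_p$.

Each $X_p(F_k)$ is isometric to a contractively complemented subspace of $S_p$. Hence $X$ is isometric to a complemented subspace of an ultrapower of $S_p$. That ultrapower fails the approximation property, so $S_p$ fails the uniform approximation property.
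\end{proof}

\end{document}
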